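\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Cl}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Sharp boundary singularities]{Sharp boundary singularities for convex functionals with full interior regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 3$ and $2-n/2<\alpha<1$ we construct a smooth uniformly convex functional $\int F(Du)\,dx$ whose minimizers are all smooth in the interior, and which has a singular $\alpha$-homogeneous minimizer in a half ball, vanishing on the flat boundary. The range of $\alpha$ is optimal. In particular, when $n \ge 5$ such a functional can have an unbounded minimizer in a smooth convex domain with smooth Dirichlet data.
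\end{abstract}
\maketitle

\section{Introduction}

We study the boundary behavior of minimizers of
\begin{equation}\label{Functional}
\int_\Omega F(Du)\,dx, \qquad u\in H^1(\Omega;\R^m),\quad \Omega\subset\R^n .
\end{equation}
The integrand is always \emph{regular}, by which we mean that it is smooth and that $\lambda I\le D^2F\le \Lambda I$ for some positive constants $\lambda,\Lambda$. The maps that minimize \eqref{Functional} for their own boundary values are then the weak solutions of
\begin{equation}\label{EL}
\Div(\nabla F(Du))=0 .
\end{equation}

Minimizers are smooth in the interior if $n=2$ (Morrey \cite{Mo}), if $m=1$ (De Giorgi \cite{DG}, Nash \cite{Na}), or if $F$ depends only on $|Du|$ (Uhlenbeck \cite{U}). For general $F$ they are not. Ne\v{c}as \cite{Ne} found the first interior singularity, \v{S}ver\'ak and Yan \cite{SY1,SY2} obtained non-Lipschitz minimizers for $n=3$ and unbounded ones for $n=5$, and Mooney and Savin \cite{MS} gave a singular example with $n=3$ and $m=2$.

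In each of the three regular cases, a minimizer that vanishes on a smooth portion of $\partial\Omega$ is also smooth up to that portion. For Uhlenbeck's structure see Hamburger \cite{H}; boundary gradient bounds for related problems are proved in \cite{CM,F,P}. In several geometric problems the boundary is even better than the interior. Minimizing harmonic maps \cite{SU}, and minimizers of the quadratic functionals of Jost and Meier \cite{JM}, can have interior singularities but have none near a smooth boundary with smooth data. In the opposite direction, Giaquinta \cite{G} constructed a boundary singularity with smooth data for a quasilinear elliptic system, which is not of the form \eqref{EL}.

For a general regular $F$, the boundary theory rests on one estimate. If $u$ is a minimizer in the half ball $B_1^+=B_1\cap\{x_n>0\}$ and vanishes on $\{x_n=0\}$, then difference quotients give
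\begin{equation}\label{H2}
u\in H^2(B_{1/2}^+).
\end{equation}
Hence $Du\in L^{2n/(n-2)}$ near the origin for $n \ge 3$, and $u\in C^{1/2}$ for $n=3$. These exponents improve by a small amount that depends on $F$, and one obtains H\"older continuity up to the boundary for $n\le 4$ (Campanato \cite{C}). Moreover, almost every boundary point is a regular point; see \cite{DKM,KM} for much more general results.

This leaves two questions. Are these boundary exponents optimal? And must they improve if $F$ is known to have no interior singularities, as happens in the cases above? To our knowledge neither question is answered in the literature. We show that the exponents are optimal in every dimension $n\ge3$, even among integrands whose minimizers are all smooth in the interior.

\begin{thm}\label{main}
Let $n\ge 3$ and $2-\frac n2<\alpha<1$. There exist $m$ and a regular integrand $F$ on $M^{m\times n}$ with the following properties.
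\begin{enumerate}
\item Every minimizer of \eqref{Functional}, in any open set $\Omega$, belongs to $C^\infty(\Omega)$. For each $\gamma\in(0,1)$, minimizers in $B_1$ satisfy
$$\|Du\|_{C^\gamma(B_{1/2})}\le C(F,\gamma)\,\|Du\|_{L^2(B_1)} .$$
\item There is a minimizer $u$ in $B_1^+$ that is smooth in $\overline{B_1^+}\setminus\{0\}$, is homogeneous of degree $\alpha$, and satisfies
$$u=0 \ \text{ on } \{x_n=0\}, \qquad c|x|^{\alpha-1}\le |Du(x)|\le C|x|^{\alpha-1}$$
for some constants $c,C>0$.
\end{enumerate}
\end{thm}

By \eqref{H2}, no minimizer as in (2) exists when $\alpha\le 2-\frac n2$. For the Dirichlet problem the theorem has the following consequence.

\begin{cor}\label{Dirichlet}
Let $n\ge3$. There is a smooth bounded convex domain $\Omega\subset\R^n$ in which each of the following occurs, for some regular $F$ satisfying Theorem \ref{main}(1) and some minimizer $u$ with boundary data in $C^\infty(\overline\Omega)$:
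\begin{enumerate}
\item $Du\notin L^q(\Omega)$, for any given $q>\frac{2n}{n-2}$;
\item $u\notin C^\gamma(\overline\Omega)$, for any given $\gamma>\frac12$ if $n=3$, and any given $\gamma>0$ if $n=4$;
\item $u\notin L^\infty(\Omega)$, if $n\ge5$.
\end{enumerate}
\end{cor}

The number $m$ comes from an approximation argument, and we have no bound for it.

Our integrands have the form $\Psi(\D u)$ plus a null Lagrangian, where $\D$ is a direct sum of Dirac operators for finitely many different flat metrics. The stress $p=\nabla\Psi(\D u)$ of any minimizer solves the linear elliptic system $\D p=0$, which gives interior regularity. The Dirichlet condition, however, gives no local boundary condition for $p$.

As in \cite{Ne,SY1,SY2,MS}, we choose the solution first and the integrand afterwards. From \cite{MS} we take the principle that it is enough to check quadratic separation from tangent planes on the image of the solution. The use of quadratic null Lagrangians to satisfy the Euler--Lagrange system identically goes back to \cite{SY1}. Here we regard the separation inequality as a condition on the single scalar kernel $\D u(x)\cdot p(y)$. A Runge type theorem shows that, with enough metrics, such kernels approximate the range of an explicit second order operator. This reduces the problem to a differential inequality in one variable, which we solve when $\alpha>2-\frac n2$.

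Section \ref{MainProof} introduces the integrands and deduces Theorem \ref{main} from an extension lemma and a key proposition. The key proposition is proved in Section \ref{Constructions}. Section \ref{Appendix} contains the proofs of the extension lemma and of the Runge type theorem.

\section{Key Proposition and Proof of Theorem \ref{main}}\label{MainProof}

Fix $n$ and $\alpha$ as in Theorem \ref{main}, and set
\begin{equation}\label{Exponents}
\kappa=\alpha-1<0,\qquad a=n+2\kappa>2 .
\end{equation}
We write $x=(x',x_n)$, $\hat x=x/|x|$, and
$$\HH=\{x_n\ge0\}\setminus\{0\},\qquad \Sigma=\HH\cap S^{n-1}.$$
Smoothness on $\HH$ or $\Sigma$ is meant up to $\{x_n=0\}$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{The Integrands}

Let $\Cl$ be the real Clifford algebra generated by $e_1,\dots,e_n$, with $e_ie_k+e_ke_i=-2\delta_{ik}$. We give it the inner product for which $1$ and the products $e_{i_1}\cdots e_{i_l}$, $i_1<\dots<i_l$, are orthonormal, and we identify $\R^n$ with the span of the $e_i$. Left multiplication by $e_i$ is orthogonal and has square $-I$, so it is skew-symmetric. For $\mu>0$ let
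$$\D_\mu=\mu\sum_{i<n}e_i\partial_i+e_n\partial_n,\qquad L_\mu=\mu^2\Delta_{x'}+\partial_n^2 .$$
Then $\D_\mu$ is formally self-adjoint and $\D_\mu^2=-L_\mu$.

\begin{defn}
A \emph{Dirac sum} is an operator
$$\D u=(\D_{\mu_1}u^1,\dots,\D_{\mu_J}u^J)$$
acting on maps $u=(u^1,\dots,u^J)$ with values in $\Cl^J\cong\R^m$.
\end{defn}

\begin{lem}\label{Interior}
Let $\D$ be a Dirac sum and let $\Phi$ be a regular function on $\R^m$. There is a regular integrand $F$ for which $u \in H^1$ solves \eqref{EL} if and only if
\begin{equation}\label{System}
\D u=\nabla\Phi(p)\quad\text{for some $p\in L^2$ with}\quad \D p=0 .
\end{equation}
This integrand satisfies Theorem \ref{main}(1).
\end{lem}

\begin{proof}
The Legendre transform $\Psi$ of $\Phi$ is regular, say $D^2\Psi\ge\lambda I$, and $\nabla\Psi=(\nabla\Phi)^{-1}$. Note that $\D u$ is a linear function of $Du$. Let
$$Q(Du)=\sum_j\big(\mu_j^2|\nabla_{x'}u^j|^2+|\partial_nu^j|^2\big),\qquad F(Du)=\Psi(\D u)-\frac\lambda2|\D u|^2+\frac\lambda2Q(Du).$$
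The first two terms of $F$ add up to a convex function and $Q$ is positive definite, so $F$ is regular. The first variations of $\frac12\int|\D u|^2$ and $\frac12\int Q(Du)$ in a direction $\psi\in C_c^\infty$ both equal $\int u\cdot\D^2\psi$. Therefore \eqref{EL} says that $\D(\nabla\Psi(\D u))=0$, which is \eqref{System}.

If \eqref{System} holds then $L_{\mu_j}p^j=0$ for each $j$, so $p$ is smooth. It follows that
\begin{equation}\label{Poisson}
\D^2u=\D(\nabla\Phi(p))
\end{equation}
is smooth, and hence so is $u$. In $B_1$, interior estimates for the operators $L_{\mu_j}$ give
$$\|Dp\|_{L^\infty(B_{3/4})}\le C\|p-\nabla\Psi(0)\|_{L^2(B_1)}\le C\|Du\|_{L^2(B_1)}.$$
Since $D^2\Phi$ is bounded, the right side of \eqref{Poisson} obeys the same bound. We conclude by the $C^{1,\gamma}$ estimate for the Poisson equation, applied to $u$ minus its mean.
\end{proof}

\subsection{Extension Lemma}

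\begin{defn}
For a function $K$ on $\HH\times\HH$ we set
$$S_K(x,y)=\tfrac12K(x,x)+\tfrac12K(y,y)-K(x,y).$$
\end{defn}

Suppose that $K(x,y)=N(x)\cdot p(y)$, and let $\phi=\frac12N\cdot p$. Then
\begin{equation}\label{Bregman}
S_K(x,y)=\phi(y)-\phi(x)-N(x)\cdot(p(y)-p(x)).
\end{equation}
A $2$-homogeneous function with gradient $N(x)$ at $p(x)$ must take the value $\phi(x)$ there. Thus $S_K$ measures the separation of such a function from its tangent planes along the image of $p$.

\begin{lem}\label{ExtensionLemma}
Let $N,p:\HH\to\R^m$ be smooth and homogeneous of degree $\kappa$. Assume that $p$ does not vanish, that $p/|p|$ is an embedding of $\Sigma$, and that $K(x,y)=N(x)\cdot p(y)$ satisfies
\begin{equation}\label{Separation}
S_K(x,y)\ge\sigma|p(x)-p(y)|^2\qquad\text{for all } x,y\in\HH
\end{equation}
with some $\sigma>0$. Then there is a regular function $\Phi$ on $\R^m$ such that $\nabla\Phi(p)=N$ in $\HH\cap B_1$.
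\end{lem}

This is a version for cones of \cite[Lemma 2.1]{MS}. We prove it in Section \ref{Appendix}.

\subsection{Key Proposition}

\begin{prop}\label{KeyProposition}
There exist a Dirac sum $\D$ and smooth maps $u,p:\HH\to\R^m$, homogeneous of degrees $\alpha$ and $\kappa$ respectively, such that
\begin{enumerate}
\item $u=0$ on $\{x_n=0\}$ and $\D p=0$ in $\HH$;
\item $p$ does not vanish, and $p/|p|$ is an embedding of $\Sigma$;
\item the kernel $K(x,y)=\D u(x)\cdot p(y)$ satisfies \eqref{Separation} for some $\sigma>0$.
\end{enumerate}
\end{prop}

The proof occupies Section \ref{Constructions}.

\subsection{Proof of Theorem \ref{main}}

Take $\D,u,p$ from Proposition \ref{KeyProposition}. Lemma \ref{ExtensionLemma} with $N=\D u$ gives a regular $\Phi$ such that \eqref{System} holds in $B_1^+$. Let $F$ be the integrand from Lemma \ref{Interior}. It satisfies (1), and $u$ solves \eqref{EL} in $B_1^+$. Since $n+2\kappa>0$ we have $u\in H^1(B_1^+)$, so $u$ is a minimizer by convexity.

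The upper bound for $|Du|$ follows from homogeneity. Letting $|y|\to\infty$ in \eqref{Separation} gives $\frac12\D u\cdot p\ge\sigma|p|^2$. Hence $|\D u|\ge2\sigma|p|\ge c|x|^\kappa$, which gives the lower bound. \qed

\begin{proof}[Proof of Corollary \ref{Dirichlet}]
Let $\Omega\subset B_1^+$ be a smooth convex domain with $\Omega\cap B_r=B_r^+$ for some $r>0$, and let $\eta\in C_c^\infty(B_r)$ equal $1$ near the origin. For $u$ as in Theorem \ref{main} we have $\eta u\in H_0^1(\Omega)$. So $u$ is the minimizer in $\Omega$ with boundary data $(1-\eta)u\in C^\infty(\overline\Omega)$. All three claims follow by taking $\alpha$ close to $2-\frac n2$.
\end{proof}

\begin{rem}
The map $\eta u$ solves $\Div(\nabla F(D(\eta u)))=f$ with $f\in C^\infty(\overline\Omega)$. The same singularities therefore occur with a smooth force and zero data on all of $\partial\Omega$.
\end{rem}

\section{Constructions}\label{Constructions}

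In this section we prove Proposition \ref{KeyProposition}. We first describe a large family of kernels that can be used away from $\{x_n=0\}$. We then build a kernel that has the required separation near $\{x_n=0\}$, and use the family to correct it elsewhere.

\subsection{Setup}

For $x,y\in\HH$ we write $X=|x|^\kappa$, $Y=|y|^\kappa$ and $d=d(x,y)=|X\hat x-Y\hat y|$, so that
\begin{equation}\label{Distance}
d^2=(X-Y)^2+XY|\hat x-\hat y|^2 .
\end{equation}
A smooth $\kappa$-homogeneous map $p$ on $\HH$ is $1$-homogeneous, hence Lipschitz, as a function of the variable $X\hat x$. Thus
\begin{equation}\label{Lipschitz}
|p(x)-p(y)|\le C\,d(x,y).
\end{equation}

\begin{defn}
A kernel $K$ on $\HH\times\HH$ is \emph{admissible} if $K(x,y)=\D u(x)\cdot p(y)$ for some Dirac sum $\D$ and some smooth maps $u,p$ on $\HH$, homogeneous of degrees $\alpha,\kappa$, with $u=0$ on $\{x_n=0\}$ and $\D p=0$.
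\end{defn}

Admissible kernels form a vector space: to add two of them, take the direct sums of the operators and of the maps.

Let $\G$ be the space of smooth, curl-free, $\kappa$-homogeneous vector fields on $\HH$. Each of them is a gradient $\nabla v$, since $\HH$ is simply connected. Let $\G_0$ be the linear span of those $\nabla v\in\G$ for which $L_\mu v=0$ for some $\mu>0$.

\begin{lem}\label{NullForms}
Let $w$ be a smooth $\alpha$-homogeneous function on $\HH$ that vanishes on $\{x_n=0\}$, and let $\xi\in\G_0$. Then for $i\ne k$ the kernel
$$\partial_iw(x)\,\xi_k(y)-\partial_kw(x)\,\xi_i(y)$$
is admissible.
\end{lem}

\begin{proof}
By linearity we may assume that $\xi=\nabla v$ with $L_\mu v=0$. Write $\D_\mu=\sum_l\nu_le_l\partial_l$, where each $\nu_l$ is $\mu$ or $1$. Take $u=w$, viewed as a multiple of $1\in\Cl$, and $p=\D_\mu(v\,e_ie_k)$. Then $\D_\mu p=0$. The map $\D_\mu u=\sum_l\nu_l\partial_lw\,e_l$ takes values in $\R^n$, and the orthogonal projection of $p$ to $\R^n$ is $\nu_k\xi_ke_i-\nu_i\xi_ie_k$. So $\D_\mu u(x)\cdot p(y)$ is $\nu_i\nu_k$ times the given kernel.
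\end{proof}

\subsection{Approximation}

For $h\in(0,1)$ and $\xi\in\G$ let
$$\Sigma_h=\Sigma\cap\{x_n\ge h\},\qquad \|\xi\|_h=\sup_\Sigma|\xi|+\sum_{j=1}^3\sup_{\Sigma_h}|D^j\xi| .$$
The following Runge type theorem is the reason for using many values of $\mu$. Its proof is in Section \ref{Appendix}.

\begin{lem}\label{Runge}
For each $h\in(0,1)$, the space $\G_0$ is dense in $\G$ for the norm $\|\cdot\|_h$.
\end{lem}

When $x_n,y_n>0$ we use the coordinates
$$s=\frac{x'}{x_n},\qquad t=\frac{y'}{y_n},\qquad z=t-s .$$
For $\beta\in C_c^\infty(\R^{n-1}\times\R^{n-1})$ let
$$[\beta](x,y)=x_n^\kappa y_n^\kappa\,\beta(s,t),$$
extended by zero to $\HH\times\HH$. We also define
\begin{equation}\label{Operator}
\LL\beta=(n-1)a\,\beta+\kappa\,z\cdot(\nabla_t-\nabla_s)\beta+\sum_{i,k<n}z_iz_k\,\partial_{s_i}\partial_{t_k}\beta .
\end{equation}

\begin{prop}\label{Approximation}
For every $\beta\in C_c^\infty(\R^{n-1}\times\R^{n-1})$ and $\epsilon>0$ there is an admissible kernel $K$ such that
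$$|K-[\LL\beta]|\le\epsilon\,XY|\hat x-\hat y|^2\qquad\text{on }\HH\times\HH .$$
In particular $|S_K-S_{[\LL\beta]}|\le\epsilon\,d^2$.
\end{prop}

\begin{proof}
{\bf Step 1: A divergence identity.} Let $b=[\beta]$ and $B_{ik}=(x_iy_k-x_ky_i)b$. These functions are homogeneous in each variable, of degrees $\kappa$ and $\alpha$ respectively. Euler's identity gives
$$\sum_{i,k=1}^n\partial_{x_i}\partial_{y_k}B_{ik}=(n+\kappa)(n+\kappa-1)\,b-y\cdot\nabla_x(x\cdot\nabla_yb).$$
We have $x\cdot\nabla_yb=x_n^{\kappa+1}y_n^{\kappa-1}(\kappa\beta-z\cdot\nabla_t\beta)$. Using $(z\cdot\nabla_s)z=-z$, we find
\begin{align*}
y\cdot\nabla_x(x\cdot\nabla_yb)&=\big[(\kappa+1+z\cdot\nabla_s)(\kappa\beta-z\cdot\nabla_t\beta)\big]\\
&=\Big[\kappa(\kappa+1)\beta-\kappa\,z\cdot(\nabla_t-\nabla_s)\beta-\sum z_iz_k\partial_{s_i}\partial_{t_k}\beta\Big].
\end{align*}
Since $(n+\kappa)(n+\kappa-1)-\kappa(\kappa+1)=(n-1)a$, it follows that
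\begin{equation}\label{DivDiv}
[\LL\beta]=\sum_{i<k}(\partial_{x_i}\partial_{y_k}-\partial_{x_k}\partial_{y_i})B_{ik}.
\end{equation}

Fix one of the functions $B=B_{ik}$. Choose $h \in (0,\frac12)$ so that the restriction of $B$ to $\Sigma\times\Sigma$ is supported in $\Sigma_{2h}\times\Sigma_{2h}$. Call a finite sum $\sum_l w^l(x)\xi^l(y)$ \emph{simple} if $\xi^l\in\G_0$ and the $w^l$ are smooth, $\alpha$-homogeneous, and supported in the cone over $\Sigma_{2h}$. By \eqref{DivDiv}, Lemma \ref{NullForms} and homogeneity, it suffices to write $\nabla_yB$ as a simple sum plus a remainder $\eta$ with
\begin{equation}\label{Remainder}
|\nabla_x\eta(x,y)|\le C\epsilon|x-y|^2\qquad\text{for }x,y\in\Sigma,
\end{equation}
where $C$ does not depend on $\epsilon$.

{\bf Step 2: A small remainder.} Extend $B(x,\cdot)$ by zero to $S^{n-1}$ and expand it in spherical harmonics $\Theta^l$:
$$B(x,y)=\sum_l w^l(x)\,|y|^\alpha\Theta^l(\hat y).$$
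The series converges with all derivatives on $\Sigma\times\Sigma$. Truncate it, and use Lemma \ref{Runge} to replace each of the finitely many fields $\nabla(|y|^\alpha\Theta^l(\hat y))$ by a nearby element of $\G_0$. We obtain a simple sum whose remainder satisfies $\eta(x,\cdot)\in\G$ and
\begin{equation}\label{Small}
\|\eta(x,\cdot)\|_h+\|\nabla_x\eta(x,\cdot)\|_h\le\epsilon\qquad\text{for }x\in\Sigma .
\end{equation}
It vanishes for $x\in\Sigma\setminus\Sigma_{2h}$.

{\bf Step 3: Correction on the diagonal.} Let $J_x\xi=(\xi,D\xi,D^2\xi)(x)$. The linear maps $M$ with $M\HH=\HH$ act on $\G$ by $\xi\mapsto M^T\xi(M\,\cdot)$, and they act transitively on $\{x_n>0\}$. So the dimension of $J_x\G$ is the same for all $x$ with $x_n>0$. By Lemma \ref{Runge}, $J_x\G_0=J_x\G$ for $x\in\Sigma_h$. Since rank is lower semicontinuous and $\Sigma_h$ is compact, there is a finite dimensional space $V\subset\G_0$ such that
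$$J_xV=J_x\G\qquad\text{for all }x\in\Sigma_h .$$
Fix an inner product on $V$. The maps $J_x|_V$ have constant rank, so their Moore--Penrose inverses $R_x$ are smooth in $x \in \Sigma_h$. Neither $V$ nor $R_x$ depends on $\epsilon$.

The expression $R_xJ_x(\eta(x,\cdot))$, extended homogeneously in $x$, is a simple sum. By \eqref{Small}, its coefficients in a basis of $V$ are at most $C\epsilon$ in $C^1(\Sigma)$. Subtract it from $\eta$. The new remainder, which we still call $\eta$, satisfies \eqref{Small} with $C\epsilon$ in place of $\epsilon$, and
$$D_y^j\eta(x,x)=0\qquad\text{for }j=0,1,2 \text{ and } x \in \HH.$$
Differentiating the identities with $j=0,1$ in $x$, we get $D_y^j\nabla_x\eta(x,x)=0$ for $j=0,1$.

Now let $x\in\Sigma_{2h}$. If $y\in\Sigma_h$, then \eqref{Remainder} follows from Taylor's formula along the geodesic from $x$ to $y$, which lies in $\Sigma_h$. If $y\in\Sigma\setminus\Sigma_h$, then $|x-y|\ge h$, and \eqref{Remainder} follows from the bound on $\sup_\Sigma|\nabla_x\eta(x,\cdot)|$.

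The last assertion of the proposition follows from \eqref{Distance}, because $K$ and $[\LL\beta]$ agree on the diagonal.
\end{proof}

\subsection{Convexity Conditions}

We look for kernels $[\LL\beta]$ with good separation. On functions of $z$ alone, \eqref{Operator} factors as
\begin{equation}\label{Factor}
\LL=(a-\vartheta)(\vartheta+n-1),\qquad\vartheta=z\cdot\nabla_z .
\end{equation}
The next lemma is the only step that needs the full strength of $a>2$, that is, of $\alpha>2-\frac n2$.

\begin{lem}\label{Profile}
There is a smooth function $f$ on $\R^{n-1}$, supported in the unit ball, such that $k=\LL f$ satisfies
$$k(0)=1,\qquad 1-k(z)\ge c\min\{1,|z|^2\}.$$
\end{lem}

\begin{proof}
Consider the smooth, positive, nonincreasing functions $\omega$ on $[0,\infty)$ that are constant near $0$ and equal to $r^{-2}$ for large $r$. They form a convex set. Put
$$g(r)=r^2\omega(r),\qquad I(\omega)=\int_0^\infty(1-g(r))\,r^{n-2}\,dr .$$
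If $\omega\le r^{-2}$ everywhere, then $I>0$. If $\omega=1$ on $[0,R]$ and $\omega\ge r^{-2}$ on $[R,\infty)$, with $R$ large, then $I<0$. A convex combination of two such functions has $I=0$, and we fix this $\omega$. Let
$$f(z)=\frac1a|z|^{1-n}\int_0^{|z|}(1-g(r))\,r^{n-2}\,dr .$$
This function is a quadratic polynomial near $0$, and it has compact support because $I=0$. It satisfies $(\vartheta+n-1)f=(1-g)/a$. By \eqref{Factor} and the inequality $rg'\le2g$,
$$1-k=g-\frac{rg'}{a}\ge\Big(1-\frac2a\Big)g\ge c\min\{1,r^2\},\qquad r=|z|,$$
and $k(0)=1$. Since \eqref{Factor} commutes with dilations, we can rescale $f$ to have support in the unit ball.
\end{proof}

Next we localize. Let $Z\subset\R^{n-1}$ be compact, and let $\chi\in C_c^\infty(\R^{n-1};[0,1])$ equal $1$ within distance $2$ of $Z$. For $\delta\in(0,1)$ define
\begin{equation}\label{Localized}
\beta_\delta(s,t)=\chi(s)\chi(t)f(z/\delta),\qquad K_\delta=[\LL\beta_\delta].
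\end{equation}
Let $\mathcal C_Z=\{x:\ x_n>0,\ x'/x_n\in Z\}$.

\begin{lem}\label{LocalSeparation}
There are constants $c,C$ such that for all small $\delta$:
\begin{enumerate}
\item $S_{K_\delta}\ge-C\sqrt\delta\,d^2$ on $\HH\times\HH$;
\item $S_{K_\delta}\ge c\,XY|\hat x-\hat y|^2$ if $x\in\mathcal C_Z$, $y_n>0$ and $|z|\le1$;
\item $S_{K_\delta}\ge\frac12X^2$ if $x\in\mathcal C_Z$, and either $y_n=0$ or $|z|>1$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $f_\delta=f(\cdot/\delta)$. By \eqref{Operator}, $\LL\beta_\delta=\chi(s)\chi(t)k(z/\delta)+E$, where
$$E=(\kappa f_\delta-\vartheta f_\delta)\,z\cdot\big(\chi(s)\nabla\chi(t)-\chi(t)\nabla\chi(s)\big)+f_\delta\,(z\cdot\nabla\chi(s))(z\cdot\nabla\chi(t)).$$
In particular $K_\delta(x,x)=x_n^{2\kappa}\chi(s)^2\ge0$. If $x_ny_n=0$ or $|z|>1$, then $K_\delta(x,y)=0$, and so $S_{K_\delta}\ge\frac12K_\delta(x,x) \ge 0$. Since $x_n^\kappa\ge X$, this proves (3). It also proves (1) at such points.

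For $x_n,y_n>0$ we have
\begin{equation}\label{Sdelta}
S_{K_\delta}=\tfrac12\big(x_n^\kappa\chi(s)-y_n^\kappa\chi(t)\big)^2+x_n^\kappa y_n^\kappa\,W,
\end{equation}
where
$$W=\chi(s)\chi(t)\big(1-k(z/\delta)\big)-E .$$
In case (2), $\chi=1$ near $s$ and $t$. Hence $E=0$ and $W\ge c|z|^2\ge c|\hat x-\hat y|^2$, which proves (2).

It remains to prove (1) where $E\ne0$. There $|z|\le\delta$, and both $s$ and $t$ lie in the support of $\chi$. The functions $f_\delta$ and $\vartheta f_\delta$ are bounded uniformly in $\delta$. Also $|\nabla\chi|^2\le C\chi$, because $\chi$ is nonnegative and has bounded second derivatives. Expanding $\chi(t)$ and $\nabla\chi(t)$ at $s$, we obtain
$$|E|\le C|z|^2(\chi(s)+\delta).$$
If $\chi(s)\ge\sqrt\delta$ and $\delta$ is small, then $\chi(t)\ge\frac12\sqrt\delta$, and $W\ge(c\delta^{-1}-C)|z|^2\ge0$. If $\chi(s)<\sqrt\delta$, then $W\ge-C\sqrt\delta|z|^2$. Finally, for $s,t$ in the support of $\chi$,
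$$x_n^\kappa y_n^\kappa|z|^2\le CXY|\hat x-\hat y|^2\le Cd^2 ,$$
so (1) follows from \eqref{Sdelta}.
\end{proof}

\subsection{Preliminary Construction}

Near $\{x_n=0\}$ we use a solution of the linear problem, in which $\D u=p$.

\begin{prop}\label{Preliminary}
Let $\D^0=\D_1\oplus\D_1\oplus\D_1$. There are smooth maps $u_0,p_0:\HH\to\Cl^3$, homogeneous of degrees $\alpha$ and $\kappa$, such that
\begin{enumerate}
\item $u_0=0$ on $\{x_n=0\}$ and $\D^0p_0=0$;
\item $p_0$ does not vanish, and $p_0/|p_0|$ is an embedding of $\Sigma$;
\item $\frac12|p_0(x)-p_0(y)|^2\ge c_0\,d^2$ for some $c_0>0$;
\item $\D^0u_0=p_0$ outside $\mathcal C_Z$, for some compact set $Z\subset\R^{n-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
For a vector $b\in\R^n$ with $b_n>0$ let
$$q_b(x)=\int_0^\infty\frac{x+\tau b}{|x+\tau b|^n}\,\tau^{n-2+\kappa}\,d\tau .$$
Since $1-n<\kappa<0$, the integral converges off the ray $-[0,\infty)b$. This ray does not meet $\HH$. The field $q_b$ is $\kappa$-homogeneous, divergence free and curl free. It is therefore real analytic, and $\D_1q_b=0$. If $\pi_b$ denotes the orthogonal projection to $b^\perp$, then
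\begin{equation}\label{Projection}
\pi_bq_b(x)=A_b(x)\,\pi_bx\qquad\text{with } A_b \text{ smooth and positive}.
\end{equation}
Choose three linearly independent such vectors $b^1,b^2,b^3$, and let $p_0=(q_{b^1},q_{b^2},q_{b^3})$.

By \eqref{Projection}, $p_0$ does not vanish. Note that for $x \ne 0$ the three subspaces $\operatorname{span}(x,b^j)$ intersect only in $\R x$, as otherwise all the $b^j$ would lie in one plane. Suppose that $p_0(y)$ is a positive multiple of $p_0(x)$, with $x,y\in\Sigma$. Then each $\pi_{b^j}y$ is a positive multiple of $\pi_{b^j}x$, so $y=x$. Similarly, suppose that $\partial_ep_0(x)$ is a multiple of $p_0(x)$ for some vector $e\perp x$. Differentiating \eqref{Projection} shows that $e\in\operatorname{span}(x,b^j)$ for each $j$, so $e=0$. This proves (2).

By (2), as a function of $X\hat x$, the map $p_0$ is $1$-homogeneous, injective on the closed half space, and an immersion away from the origin. Restricting to $\max\{X,Y\}=1$, we get (3) by compactness.

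Since $e_n$ is invertible, the hyperplane $\{x_n=0\}$ is noncharacteristic for $\D^0$. By the Cauchy--Kovalevskaya theorem, the problem
$$\D^0w=p_0,\qquad w=0\ \text{ on }\{x_n=0\}$$
has a unique analytic solution near $\partial\Sigma$. The map $x\cdot\nabla w-\alpha w$ solves the same problem with zero right side, so it vanishes. Thus $w$ extends to an $\alpha$-homogeneous solution in a cone $\{|x_n|<h|x|\}$. Let $u_0$ be $w$ times a $0$-homogeneous cutoff function that is supported in this cone and equals $1$ on $\{|x_n|\le h|x|/2\}$. Then (1) and (4) hold.
\end{proof}

\subsection{Proof of Key Proposition}

Take $u_0,p_0,Z$ and $c_0$ from Proposition \ref{Preliminary}, and let
$$K_0(x,y)=\D^0u_0(x)\cdot p_0(y),\qquad K_*(x,y)=p_0(x)\cdot p_0(y).$$
The kernel $K_0$ is admissible, while
$$S_{K_*}=\tfrac12|p_0(x)-p_0(y)|^2\ge c_0d^2 .$$
The two kernels agree unless $x\in\mathcal C_Z$.

{\bf Step 1: Removing the difference to first order on the diagonal.} For $x_n,y_n>0$ write
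$$K_*-K_0=x_n^\kappa y_n^\kappa\big(r_0(s)+r_1(s)\cdot z+O(|z|^2)\big)\qquad\text{as } z\to0 .$$
Here $r_0$ and $r_1$ are smooth and supported in $Z$. Let $\zeta\in C_c^\infty(\R^{n-1})$ equal $1$ near $0$, and define
$$\beta_*=\zeta(z)\big(b_0(s)+b_1(s)\cdot z\big),\qquad b_0=\frac{r_0}{(n-1)a},\qquad b_1=\frac{r_1+\kappa\nabla b_0}{n(a-1)} .$$
By \eqref{Operator},
\begin{align*}
\LL\beta_*&=(n-1)a\,b_0+\big(n(a-1)b_1-\kappa\nabla b_0\big)\cdot z+O(|z|^2)\\
&=r_0+r_1\cdot z+O(|z|^2).
\end{align*}
The kernel $T=K_0+[\LL\beta_*]-K_*$ is smooth on $\HH\times\HH$ and $\kappa$-homogeneous in each variable. It vanishes unless $x\in\mathcal C_Z$, and it vanishes to second order on $\{\hat x=\hat y\}$. Hence $S_T=-T$, and
\begin{equation}\label{Error}
|S_T|\le C_1XY|\hat x-\hat y|^2,\qquad S_T=0\ \text{ if }x\notin\mathcal C_Z .
\end{equation}

{\bf Step 2: Absorbing the error.} With $\beta_\delta$ and $K_\delta$ as in \eqref{Localized}, let
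$$\bar K=K_0+[\LL(\beta_*+A\beta_\delta)]=K_*+T+AK_\delta .$$
We claim that if we choose first $A$ large and then $\delta$ small, we have
\begin{equation}\label{Claim}
S_{\bar K}=S_{K_*}+S_T+AS_{K_\delta}\ge\tfrac12c_0d^2\qquad\text{on }\HH\times\HH .
\end{equation}

{\bf Case 1:} $x\in\mathcal C_Z$, $y_n>0$ and $|z|\le1$. By \eqref{Error} and Lemma \ref{LocalSeparation}(2), we have $S_T+AS_{K_\delta}\ge0$ once $A$ is large, independently of $\delta$.

{\bf Case 2:} $x\in\mathcal C_Z$, and either $y_n=0$ or $|z|>1$. Since $Z$ is compact, $|\hat x-\hat y|$ is bounded below. Hence $d^2\ge cY^2$. By \eqref{Error} and Lemma \ref{LocalSeparation}(3),
$$S_T+AS_{K_\delta}\ge-4C_1XY+\frac A2X^2\ge-\frac{8C_1^2}{A}Y^2\ge-\frac12c_0d^2$$
once $A$ is large, again independently of $\delta$. We now fix $A$.

{\bf Case 3:} $x\notin\mathcal C_Z$. Then $S_T=0$, and Lemma \ref{LocalSeparation}(1) gives
$$AS_{K_\delta}\ge-CA\sqrt\delta\,d^2\ge-\tfrac12c_0d^2$$
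for small $\delta$. This proves \eqref{Claim}.

{\bf Step 3: Conclusion.} Apply Proposition \ref{Approximation} to $\beta_*+A\beta_\delta$ with $\epsilon=c_0/4$. We obtain an admissible kernel $K'(x,y)=\D'u'(x)\cdot p'(y)$ such that
$$S_{K_0+K'}\ge\tfrac14c_0d^2 .$$
Let $\D=\D^0\oplus\D'$, $u=(u_0,u')$ and $p=(p_0,p')$, so that $\D u(x)\cdot p(y)=K_0+K'$. Property (1) of Proposition \ref{KeyProposition} holds by construction. Property (2) is inherited from $p_0$. Property (3) follows from the last inequality and \eqref{Lipschitz}. \qed

\section{Appendix}\label{Appendix}

\subsection{Convex Extension Lemma}

We follow the scheme of \cite[Lemma 2.1]{MS}, which consists of a local extension, a supremum of tangent paraboloids, and a gluing. Since the image of $p$ is unbounded, we keep every function homogeneous until the last step.

\begin{proof}[Proof of Lemma \ref{ExtensionLemma}]
Let $\phi=\frac12N\cdot p$ and $\Gamma=p(\HH)$. As $\kappa\ne0$, the set $\Gamma$ is a cone, and $p$ is a diffeomorphism onto it. By \eqref{Separation}, $S_K(x,\cdot)$ has a minimum at $x$. In view of \eqref{Bregman}, this gives
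\begin{equation}\label{Closed}
d\phi=N\cdot dp
\end{equation}
in $\{x_n>0\}$, and then in $\HH$ by continuity.

{\bf Step 1: Local extension.} Extend $p$ and $N$ smoothly and homogeneously to a slightly larger open cone, on which $p$ is still an embedding. For $q$ in a small conical neighborhood of $\Gamma$, let $p(x)$ be the point nearest to $q$ on the extended image, and set
$$G(q)=\phi(x)+N(x)\cdot(q-p(x))+\frac A2|q-p(x)|^2 .$$
The function $G$ is smooth and $2$-homogeneous. By \eqref{Closed}, $G(p)=\phi$ and $\nabla G(p)=N$ in $\HH$. Write
$$\Delta_G(q,q')=G(q')-G(q)-\nabla G(q)\cdot(q'-q).$$
Then \eqref{Separation} says that $\Delta_G\ge\sigma|q-q'|^2$ on $\Gamma\times\Gamma$. So $D^2G\ge2\sigma I$ on the tangent spaces of $\Gamma$. At points of $\Gamma$, the Hessian of the last term in $G$ is $A$ times the normal projection. For $A$ large we therefore have $D^2G\ge\sigma I$ in a conical neighborhood $U_0$ of $\Gamma$. After shrinking $U_0$ we also have $|\nabla G(q)|\le C|q|$ there.

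We claim that in a smaller open conical neighborhood $U$ of $\Gamma$,
\begin{equation}\label{NbhdSeparation}
\Delta_G(q,q')\ge\frac\sigma2|q-q'|^2\qquad\text{for all }q,q'\in U .
\end{equation}
If not, there are pairs $q_j,q_j'$ that violate \eqref{NbhdSeparation}, satisfy $\max\{|q_j|,|q_j'|\}=1$, and converge to points $q,q'\in\Gamma\cup\{0\}$. Both $G$ and $\nabla G$ extend continuously by zero to the origin, so the stronger inequality on $\Gamma$ forces $q=q'\neq0$. For large $j$ the segment from $q_j$ to $q_j'$ then lies in $U_0$, and Taylor's formula gives a contradiction.

{\bf Step 2: Global extension.} For $q'\in\R^m$ define
\begin{align*}
G_1(q')&=\sup_{q\in U}\Big\{G(q)+\nabla G(q)\cdot(q'-q)+\frac\sigma4|q'-q|^2\Big\}\\
&=\frac\sigma4|q'|^2+\sup_{q\in U}\Big\{\Big(\nabla G(q)-\frac\sigma2q\Big)\cdot q'-G(q)+\frac\sigma4|q|^2\Big\}.
\end{align*}
Letting $q'\to0$ in \eqref{NbhdSeparation} gives $G(q)\ge\frac\sigma2|q|^2$, so $G_1$ is finite. It is $2$-homogeneous, $G_1-\frac\sigma4|\cdot|^2$ is convex, and $G_1=G$ in $U$ by \eqref{NbhdSeparation}.

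{\bf Step 3: Smoothing.} Let $\rho_\epsilon$ be a standard mollifier on the space of $m\times m$ matrices, and put
$$G_{1,\epsilon}(q)=\int G_1(q+Mq)\,\rho_\epsilon(M)\,dM .$$
This function is $2$-homogeneous. It is smooth for $q\ne0$, because it is a convolution over $GL(m)$, which acts transitively on $\R^m\setminus\{0\}$. We have $D^2G_{1,\epsilon}\ge\frac\sigma2(1-\epsilon)^2I$, and $G_{1,\epsilon}\to G$ in $C^2_{loc}(U)$ as $\epsilon\to0$. Let $\eta$ be a $0$-homogeneous cutoff function that is supported in $U$ and equals $1$ near $\Gamma$. For small $\epsilon$, the $2$-homogeneous function
$$G_2=G_{1,\epsilon}+\eta\,(G-G_{1,\epsilon})$$
equals $G$ near $\Gamma$, and it is smooth with $\frac\sigma4I\le D^2G_2\le CI$ away from the origin. In particular $G_2\in C^{1,1}(\R^m)$.

It remains to smooth $G_2$ at the origin. Since $\kappa<0$, we have $r=\inf_{\HH\cap B_1}|p|>0$. Let $\zeta\in C_c^\infty(B_{r/2})$ equal $1$ in $B_{r/4}$, let $G_{2,\epsilon}$ be an ordinary mollification of $G_2$, and set
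$$\Phi=G_2+\zeta\,(G_{2,\epsilon}-G_2).$$
The function $G_{2,\epsilon}$ has the same Hessian bounds as $G_2$, and it converges to $G_2$ in $C^2(\overline{B_{r/2}}\setminus B_{r/4})$. So $\Phi$ is regular for small $\epsilon$, and $\nabla\Phi(p)=\nabla G(p)=N$ in $\HH\cap B_1$.
\end{proof}

\subsection{Density of $\G_0$}

\begin{proof}[Proof of Lemma \ref{Runge}]
Let $\mathcal S$ be the Schwartz space of the closed half space $\{x_n\ge0\}$. For $g\in\mathcal S$ define
$$\mathcal Mg(x)=\int_0^\infty\lambda^{-\kappa-1}(\nabla g)(\lambda x)\,d\lambda .$$
Since $\kappa<0$, this is a continuous linear map from $\mathcal S$ to $(\G,\|\cdot\|_h)$. If $L_\mu g=0$, then $\mathcal Mg\in\G_0$.

{\bf Step 1.} We show that each $\xi\in\G$ equals $\mathcal Mg$ for some compactly supported $g\in\mathcal S$. We have $\nabla(x\cdot\xi)=\alpha\xi$. So if $\alpha\ne0$, then $\xi=\nabla v$ with $v$ homogeneous of degree $\alpha$. In this case take $g=\eta(|x|)v$, where $\eta\in C_c^\infty(0,\infty)$ and $\int\eta(\lambda)\,d\lambda/\lambda=1$. Then $\int_0^\infty\lambda^{-\alpha-1}g(\lambda x)\,d\lambda=v(x)$, and differentiating gives $\mathcal Mg=\xi$.

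If $\alpha=0$, then $x\cdot\xi$ is constant, so $\xi$ is a field of the previous type plus a multiple of $\nabla\log|x|$. The field $\nabla\log|x|$ equals $\mathcal Mg$ for any radial, compactly supported $g$ that is $-1$ near the origin.

{\bf Step 2.} We remove the low and high tangential frequencies of $g$. Let $\varphi$ be an even function on $\R^{n-1}$ whose Fourier transform is real, belongs to $C_c^\infty$, and equals $1$ near $0$. Let $g_R$ be the convolution of $g$ in the variable $x'$ with $R^{1-n}\varphi(\cdot/R)$. Then $g_{1/R}\to g$ in $\mathcal S$ as $R\to\infty$.

For $R\ge1$, the function $g_R$ is supported in a fixed slab $\{x_n\le C\}$, and
$$|D^jg_R(x)|\le C_jR^{1-n}(1+|x|/R)^{-n}.$$
It follows that $\sup_\Sigma|\mathcal Mg_R|\le CR^{1-n-\kappa}$. At points of $\Sigma_h$, only the range $\lambda\le C/h$ contributes to the integrals for $D^j\mathcal Mg_R$, so these derivatives are $O(R^{1-n})$. As $\kappa>1-n$, we get $\|\mathcal Mg_R\|_h\to0$.

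We may therefore replace $g$ by $g_{1/R}-g_R$. The Fourier transform $\tilde g(\zeta,x_n)$ of $g$ in the variable $x'$ is then smooth and compactly supported in $\{\zeta\ne0\}\times[0,\infty)$.

{\bf Step 3.} Write
$$\tilde g(\zeta,x_n)=\tau\,P(\zeta,\tau),\qquad\tau=e^{-|\zeta|x_n}.$$
The function $P$ vanishes for small $\tau$, so it is smooth on $\R^{n-1}\times[0,1]$. Its support in $\zeta$ lies in a compact annulus. The Bernstein polynomials
$$P_l(\zeta,\tau)=\sum_{j=0}^lP(\zeta,j/l)\binom lj\tau^j(1-\tau)^{l-j}$$
are supported in the same annulus, and they converge to $P$ uniformly with all derivatives. On this annulus the factor $\tau$ decays exponentially in $x_n$. Hence $\tau P_l\to\tilde g$ in the Schwartz topology, as functions of $(\zeta,x_n)$.

We can write
$$\tau P_l=\sum_{\mu=1}^{l+1}a_\mu(\zeta)\,e^{-\mu|\zeta|x_n},$$
where $a_\mu\in C_c^\infty(\R^{n-1}\setminus\{0\})$ and $a_\mu(-\zeta)=\overline{a_\mu(\zeta)}$. The inverse Fourier transform of the term with index $\mu$ is a real function in $\mathcal S$ that is annihilated by $L_\mu$. So $g$ is a limit in $\mathcal S$ of finite sums of such functions, and $\mathcal Mg$ lies in the closure of $\G_0$.
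\end{proof}

\end{document}
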